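# A Complexity Trichotomy for Stochastic Satisfiability over Arbitrary Finite Constraint Languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic Boolean satisfiability (SSAT) and its finite-domain counterpart describe games in which decisions alternate with random events. They underlie symbolic methods for probabilistic planning and model checking. This article determines their complexity for every finite constraint language over every finite domain. Computing the value of a formula is either possible in polynomial time, equivalent to #P, or equivalent to PSPACE. The theorem covers weighted constraints and universal quantifiers.

The polynomial cases are those in which the problem without decisions is already easy. In the intermediate cases, an optimal move can be chosen by looking only at which moves are feasible. A single gadget that violates this rule suffices to encode quantified Boolean formulae. As applications, we obtain an explicit classification for SSAT and show that multistage stochastic linear programming with independent right-hand sides is PSPACE-hard.

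## Introduction

Stochastic Boolean satisfiability goes back to Papadimitriou's games against nature [Pap85]. In an SSAT formula, a decision maker assigns some variables while coin flips assign the others in between. The aim is to maximize the probability that a list of clauses is satisfied. The same model over larger finite domains is known as *stochastic constraint satisfaction* [Wal02], and a third, adversarial kind of variable is sometimes added [LMP01].

These formalisms serve as back ends in probabilistic planning [LMP01] and in bounded model checking of probabilistic systems [FHT08]. Teige and Fränzle [TF12] extended the latter from falsification to verification by means of Craig interpolation. Their interpolants carry Boolean information, such as the states from which a target may be reachable, and the probabilities are left to an SSAT solver. Two questions lie behind this division of labour. For which kinds of constraints can the probabilities be computed efficiently? And when does Boolean information determine the optimal decisions?

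SSAT is PSPACE-complete [Pap85], even for clauses with two literals [TF10]. However, we know of no analogue of Schaefer's classification [Sch78] for it, let alone for larger domains. Much more is known when some kinds of quantifiers are absent. With existential quantifiers alone, every finite constraint language is in P or NP-complete [Bul17, Zhu20]. With uniform randomized quantifiers alone, it is in FP or #P-hard [Bul13, DR13, CCL16]. With existential and universal quantifiers, several further complexity classes occur [ZM22], and every language is in $\Pi_2^P$ or PSPACE-complete [Zhu24]. Stochastic constraint satisfaction contains all of these problems, so one might expect a still more complicated landscape.

In this article, we prove that there are only three cases. Every finite language over a finite domain gives a problem that is in FP, equivalent to #P, or equivalent to PSPACE. The first boundary does not depend on which decision makers are present. The second is governed by what we call a *reversal*: a family of situations that offer the same feasible moves but have no optimal move in common. Without a reversal, Boolean information suffices for optimal play. With one, the problem is PSPACE-hard.

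Several tools come from the theory of counting problems. Our polynomial-time algorithm adapts that of Cai, Chen and Lu [CCL16], and our notion of balance is a version of theirs. The treatment of constants is a variant of the pinning lemma of Bulatov and Dalmau [BD07]. Approximating interaction strengths by series and parallel compositions is a standard device, used for instance in [GJ08]. The main new contribution is the notion of reversal, together with the algorithm and the hardness proof on its two sides.

**Structure of the article.** Section 1 introduces the problem, and Section 2 states the trichotomy. Section 3 gives the algorithms, and Section 4 proves PSPACE-hardness. Applications follow in Section 5, and Section 6 concludes.

## 1. Stochastic constraint satisfaction

A *template* $T$ consists of

- a finite domain $D$ with $d$ elements,
- a finite set $\mathcal F$ of functions $f:D^k\to\mathbb Q_{\ge0}$, where relations are regarded as 0/1-valued functions,
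- a set $\mathcal M$ of rational distributions on $D$ with full support that contains the uniform distribution, and
- a set $\mathcal P\subseteq\{\exists,\forall\}$ of *players*.

A *formula* over $T$ has the form $Q_1x_1\ldots Q_nx_n:\varphi$. Each $Q_i$ is a player or a randomized quantifier $\mathsf R^\mu$ with $\mu\in\mathcal M$. The matrix $\varphi$ is a product of *constraints*, that is, functions from $\mathcal F$ applied to tuples of variables. The semantics is

$$
\exists x:G=\max_{a\in D}G[a/x],\qquad
\forall x:G=\min_{a\in D}G[a/x],\qquad
\mathsf R^\mu x:G=\sum_{a\in D}\mu(a)\,G[a/x].
$$

We write $\mathsf R$ for the uniform quantifier. The problem $\mathrm{Val}(T)$ asks for the value of a closed formula whose distributions are given in binary. SSAT over a fixed set of clause types is the case where $D=\{0,1\}$, $\mathcal P=\{\exists\}$, and $\mathcal M$ contains all rational distributions with full support.

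All values arising in the evaluation of a formula have a common denominator and numerators of polynomial length. Hence $\mathrm{Val}(T)$ is solvable in polynomial space, and by binary search it is equivalent to the usual threshold problem. Throughout, hardness and equivalence refer to polynomial-time Turing reductions, and the template is fixed.

A formula with free variables defines a function. Let $\mathcal C$ be the set of positive rational multiples of such functions. Let $\mathcal C^c$ be the corresponding set when elements of $D$ may also appear as arguments of constraints.

Every quantifier is monotone and commutes with multiplication by a nonnegative factor that does not depend on its variable. The product of two formulae is therefore defined by concatenating their prefixes. Thus $\mathcal C$ and $\mathcal C^c$ are closed under products, under permuting and identifying arguments, and under quantification, including summation over an argument. Likewise, a member of $\mathcal C$ may be used as a constraint in an instance: we append its prefix and divide out the known scalar. For a binary function $K$, the notation $K^\ell$ means the matrix power. It is defined by a path of $\ell$ copies of $K$.

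The *feasibility problem* $\mathrm{Feas}(T)$ asks whether a closed formula with constants has positive value. For this question, a randomized quantifier behaves like an existential one. So $\mathrm{Feas}(T)$ is a quantified constraint satisfaction problem (QCSP) over a finite set of relations, namely the supports of the functions in $\mathcal F$ with constants substituted for some arguments. If $\forall\notin\mathcal P$, it lies in NP.

We rely on four published results. A *Mal'tsev operation* is a map $m:D^3\to D$ with $m(a,b,b)=m(b,b,a)=a$.

**Theorem 1.1.**

1. [BG05] Let $K$ be a symmetric nonnegative rational matrix with $K(a,b)>0$ and $K(a,a)K(b,b)>K(a,b)^2$ for some $a,b$. Then computing $\sum_{\sigma:V\to D}\prod_{uv\in E}K(\sigma(u),\sigma(v))$ for a given multigraph $(V,E)$ is #P-hard.
2. [BBC+09] The QCSP over a finite set of relations preserved by a Mal'tsev operation is in P.
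3. [Zhu24] The QCSP over any finite set of relations on a finite domain is in $\Pi_2^P$ or PSPACE-complete.
4. [TW92] Let $g(x,w)$ be a nonnegative integer function computable in polynomial time with an oracle from the polynomial hierarchy. Then $\sum_w g(x,w)$, taken over all $w$ of a given polynomial length, is in $\mathrm{FP}^{\#\mathrm P}$.

Item 1 is the case of the Bulatov–Grohe theorem in which a connected component of $K$ has a loop and rank at least two. Item 3 is needed only when $\forall\in\mathcal P$.

## 2. Balance and reversals

For $F\in\mathcal C$ and an assignment $h$ to all arguments but one, we call the unary function $F(\cdot,h)$ a *column* of $F$. By symmetry of the arguments, we usually take the remaining argument to be the first. A column is what a player faces after history $h$. Its support is the set of feasible moves, and its entries are their values. We call a value *better* if it is larger for $\exists$ and smaller for $\forall$.

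**Definition 2.1.** A function is *balanced* if any two of its columns are proportional or have disjoint supports. The template $T$ is *balanced* if every member of $\mathcal C$ is.

A *reversal* consists of a player $P\in\mathcal P$, a function $F\in\mathcal C$ and a nonempty set $U\subseteq D$ with the following property: no element of $U$ is a best move for $P$ in all columns of $F$ with support $U$. If $P=\forall$, we require $U=D$.

The last requirement reflects that $\forall$ simply picks a zero whenever there is one.

**Example.** Let $D=\{0,1\}$ and $\mathcal P=\{\exists\}$, with fair coins only. The clause $\neg x\vee\neg h$ has the columns $(1,1)$ and $(1,0)$, so it is not balanced. It gives no reversal, because the move $0$ is always best. Implications behave differently. The function

$$
F(x,h,h')=\sum_{y,y'}(x\to y)(h\to y)(y'\to x)(y'\to h')
$$

has the column $(2,1)$ at $h=h'=0$ and the column $(1,2)$ at $h=h'=1$. This is a reversal.

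**Theorem 2.2 (Trichotomy).** Let $T$ be any template.

1. If $T$ is balanced, then $\mathrm{Val}(T)$ is in FP.
2. If $T$ is not balanced, has no reversal, and $\mathrm{Feas}(T)\in\Pi_2^P$, then $\mathrm{Val}(T)$ is equivalent to #P.
3. If $T$ has a reversal, or $\mathrm{Feas}(T)$ is PSPACE-hard, then $\mathrm{Val}(T)$ is equivalent to PSPACE.

By Theorem 1.1(3), every template satisfies one of these hypotheses. Without universal quantifiers the conditions on $\mathrm{Feas}(T)$ can be dropped, and Definition 2.1 alone decides the case. The three items are proved in Propositions 3.2, 3.5 and 4.5.

## 3. Computation of values

Throughout this section, for a given formula, put

$$
V_i(x_1,\ldots,x_i)=Q_{i+1}x_{i+1}\ldots Q_nx_n:\varphi .
$$

Thus $V_n=\varphi$, the value is $V_0$, and every $V_i$ belongs to $\mathcal C$.

### 3.1. Balanced templates

We first deal with the Boolean part of the problem.

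**Lemma 3.1.** If $T$ is balanced, then $\mathrm{Feas}(T)$ is in P.

*Proof.* Call a relation *definable* if it is the support of a member of $\mathcal C$. Products and sums show that definable relations are closed under conjunction and projection. We claim that every definable relation on pairs of tuples satisfies

$$
R(u,v)\wedge R(u',v)\wedge R(u,v')\ \Rightarrow\ R(u',v'). \tag{3.1}
$$

We use induction on the length of $v$, for all lengths of $u$. Length zero is trivial. Otherwise consider the definable relation

$$
S(x,u,u')=\exists y:R(u,x,y)\wedge R(u',x,y),
$$

where $x$ is a single variable and $y$ a tuple. The set $\{x:S(x,u,u)\}$ contains $v_1$ and $v_1'$, and the set $\{x:S(x,u,u')\}$ contains $v_1$. These are intersecting supports of two columns of one function, so they are equal. Hence some $y$ satisfies $R(u,v_1',y)$ and $R(u',v_1',y)$. The induction hypothesis, with left parts $(u,v_1')$ and $(u',v_1')$, gives $R(u',v')$.

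Now take one variable for each element of $D^3$. For every $f\in\mathcal F$ and all tuples $p,q,r$ in its support, impose that support on the variables indexed by the triples $(p_j,q_j,r_j)$. The solutions are exactly the ternary operations that preserve all supports. Project them onto the two disjoint blocks

$$
\{(a,b,b):a,b\in D\}\qquad\text{and}\qquad\{(b,b,a):a\ne b\}.
$$

The coordinate projections $\pi_1,\pi_2,\pi_3$ are solutions. Of these, $\pi_2$ and $\pi_3$ agree on the first block, while $\pi_1$ and $\pi_2$ agree on the second. By (3.1), some solution agrees with $\pi_1$ on the first block and with $\pi_3$ on the second. This is a Mal'tsev operation. It is idempotent, so it also preserves the relations obtained by substituting constants, and Theorem 1.1(2) applies. ∎

**Proposition 3.2.** If $T$ is balanced, then $\mathrm{Val}(T)$ is in FP.

*Proof.* Suppose $V_i(h,a)>0$ for some history $h$, and put

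$$
r_i(a)=V_{i-1}(h)/V_i(h,a).
$$

This ratio does not depend on $h$. Indeed, all columns $V_i(h,\cdot)$ that are positive at $a$ are proportional, and $Q_i$ is homogeneous. We compute the tables $r_n,r_{n-1},\ldots,r_1$ in this order.

Once $r_{i+1},\ldots,r_n$ are known, we can evaluate $V_i$ at any point. Lemma 3.1 tells us whether the value is positive. If it is, we extend the point one variable at a time, keeping every $V_j$ with $j>i$ positive. For the resulting assignment $x$,

$$
V_i(x_1,\ldots,x_i)=\varphi(x)\prod_{j>i}r_j(x_j).
$$

To obtain $r_i(a)$, we find a history $h$ with $V_i(h,a)>0$, if there is one. This takes polynomially many feasibility queries, in which the unassigned variables of $h$ are quantified by $\mathsf R$. We then evaluate the $d$ entries of $V_i(h,\cdot)$ and apply $Q_i$.

Each $r_i(a)$ is a ratio of two numbers of polynomial length, so the computation takes polynomial time. Finally we evaluate $V_0$. ∎

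Balance refers to all functions definable with the help of the players. The next result shows that the players are in fact irrelevant to it.

**Theorem 3.3.** A template is balanced if and only if the same template without players is balanced.

*Proof.* Only the "if" direction needs proof. Call a class of nonnegative real functions *good* if all its members are balanced and it is closed under products, positive scalars, rearrangement of arguments, and the quantifiers $\mathsf R^\mu$. By assumption, the player-free functions generate a good class.

In this proof only, $G^t$ denotes the pointwise power, defined to be zero wherever $G$ is zero. We claim that if $\mathcal K$ is good, $G\in\mathcal K$ and $t$ is real, then the class generated by $\mathcal K$ and $G^t$ is good.

Every member of this class has the form

$$
F_t=\mathsf R^{\mu_1}y_1\ldots\mathsf R^{\mu_k}y_k:H\cdot (G')^t\qquad\text{with }H,G'\in\mathcal K .
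$$

Regard $t$ as a parameter. The support of $F_t$ does not depend on $t$, and $F_t\in\mathcal K$ when $t$ is a positive integer. Take two columns with intersecting supports. Each of their $2\times2$ minors is a finite sum $\sum_\lambda c_\lambda\lambda^t$ over distinct positive reals $\lambda$, and it vanishes at all positive integers $t$. By the Vandermonde determinant, all $c_\lambda$ are zero. So the minor vanishes for every $t$, which proves the claim.

Now consider a formula with players, possibly with free variables. Working from the innermost quantifier outwards, we approximate each $V_j$ by functions that lie in good classes, have the same support as $V_j$, and converge to $V_j$ as $k\to\infty$. This shows that $V_j$ is balanced, since vanishing minors pass to the limit.

A randomized quantifier is applied unchanged. We replace $\exists x:G$ by $(\sum_xG^k)^{1/k}$, which is within a factor $d^{1/k}$ of the maximum. For a universal quantifier, we use that the function being quantified is already known to be balanced. Either none of its columns has full support, and the whole formula defines the zero function, or all its nonzero columns have full support. In the latter case we replace $\forall x:G$ by $(\sum_xG^{-k})^{-1/k}$. ∎

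### 3.2. Templates without reversals

**Lemma 3.4.** If $T$ is not balanced, then $\mathcal C$ contains a symmetric positive semidefinite matrix $K$ with $K(a,b)>0$ and $K(a,a)K(b,b)>K(a,b)^2$ for some $a,b$. In particular, $\mathrm{Val}(T)$ is #P-hard.

*Proof.* Let $c,c'$ be non-proportional columns of some $F\in\mathcal C$, both positive at $a$. Choose $b$ with $c(a)c'(b)\ne c(b)c'(a)$, and put

$$
K(x,x')=\sum_hF(x,h)F(x',h).
$$

This is the Gram matrix of the rows of $F$. Rows $a$ and $b$ are linearly independent, so their minor is positive. At least one of $c(b),c'(b)$ is positive, so $K(a,b)>0$. The sum in Theorem 1.1(1) is a known multiple of the value of a formula over $T$. ∎

Together with Proposition 3.2 and Theorem 3.3, this shows that either $\mathrm{Val}(T)$ is in FP or its player-free part is already #P-hard. Adding decisions never destroys an efficient counting algorithm.

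**Proposition 3.5.** If $T$ has no reversal and $\mathrm{Feas}(T)\in\Pi_2^P$, then $\mathrm{Val}(T)\in\mathrm{FP}^{\#\mathrm P}$. If moreover $T$ is not balanced, then $\mathrm{Val}(T)$ is equivalent to #P.

*Proof.* For each index $i$ that belongs to a player, we compute a table $\tau_i$. It assigns to every $U\subseteq D$ a move that is best in all columns $V_i(h,\cdot)$ with support $U$. If $U=\emptyset$, any move will do. If $Q_i=\forall$ and $U\ne D$, any move outside $U$ will do. In the remaining cases such a move exists because there is no reversal.

We proceed from the last index to the first. Suppose the tables beyond $i$ are known. Then $V_i(h,a)$ is the expected value of $\varphi$ when the players follow these tables. Given the outcomes of the later randomized variables, the resulting play is computable in polynomial time with an oracle for $\mathrm{Feas}(T)$. So is the support of $V_i(h,\cdot)$. After clearing denominators, Theorem 1.1(4) therefore allows us to compute

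$$
S_i(U,a)=\sum_{h\,:\ \operatorname{supp}V_i(h,\cdot)=U}V_i(h,a).
$$

Some move is best in every summand. Hence any move that is best for $S_i(U,\cdot)$ is best in every summand, and we take it as $\tau_i(U)$.

Once all tables are known, one more such sum gives $V_0$. The last assertion follows from Lemma 3.4. ∎

The proof answers the second question of the introduction. In the absence of reversals, an optimal strategy consists of a constant-size table for each variable. The tables consult only the Boolean projections of the formula, which are the kind of information that interpolants describe.

## 4. PSPACE-hardness from a reversal

A reversal may involve many domain elements, and it gives no direct access to negation or to hard constraints. We therefore start from a game that needs very little, namely two states and a tendency of variables to agree. Section 4.1 shows that this game is PSPACE-hard. Section 4.2 extracts two states from any reversal, and Section 4.3 carries out the simulation.

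### 4.1. Attractive games

Fix a player $P$ and a rational $0<p<1$. An *attractive game* is a prefix over Boolean variables $\xi_i$ together with a payoff

$$
u(\xi)=\sum_i\beta_i\xi_i+\sum_{i<j}J_{ij}\xi_i\xi_j,\qquad \beta_i\in\mathbb Q,\quad J_{ij}\in\mathbb Q_{\ge0}.
$$

Each variable is either a decision of $P$ or an independent coin that shows $1$ with probability $p$. The value $\mathrm{val}(u)$ is defined as in Section 1, although the payoff may now be negative. We call the $\beta_i$ *fields* and the $J_{ij}$ *couplings*.

**Lemma 4.1.** For every $P$ and $p$, computing the value of an attractive game is PSPACE-hard.

*Proof.* Write $[I]_s=\min(\max(I,0),s)$. We first describe a *gate*. It has a height $s>0$, an earlier variable $y^\circ$ as its predecessor, and an input $I$, which is an affine function of earlier coins with nonnegative slopes.

For $P=\exists$, the gate is a new decision $y$ with payoff term $y(I+sy^\circ-s)$. Suppose the rest of the game is worth $gy$ plus terms that depend on neither $y$ nor $y^\circ$, where $g$ depends only on earlier coins. Optimizing over $y$ gives

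$$
\max(0,\,I+g+sy^\circ-s)=[I+g]_s\,y^\circ+\max(0,\,I+g-s).
$$

We say that the gate *receives* $g$ and *passes* $[I+g]_s$ to its predecessor.

For $P=\forall$, the same term passes $s-[I+g]_s$. In that case we insert a further decision $y'$ just before $y$. We make $y'$ the predecessor of $y$ and give it the term $y'(sy^\circ-s)$. The two decisions together again pass $[I+g]_s$. In both cases all couplings are nonnegative.

Now take a quantified Boolean formula with variables $v_1,\ldots,v_n$ and $m\ge1$ clauses. Represent the literal $v_i$ by a coin $r_i$ and the literal $\neg v_i$ by another coin $r_i'$. Call this pair *valid* if $r_i\ne r_i'$. The game has a parameter $y_0\in\{0,1\}$ and is played in the order

$$
r_1,r_1',y_1,\ \ldots,\ r_n,r_n',y_n,\ \text{followed by one gate per clause}.
$$

A clause gate has height $1$ and predecessor $y_n$. Its input is the sum of the coins representing its literals. Thus $y_n$ receives the number of clauses that contain a coin showing $1$.

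The gate $y_i$ has height $s_i$, predecessor $y_{i-1}$, and input $(m+1)(r_i+r_i'-1)-\theta_i$. Here $s_n=1$ and $\theta_n=m-1$, and for $i<n$,

$$
s_i=p(1-p)s_{i+1},\qquad
\theta_i=\begin{cases}p^2s_{i+1}&\text{if }v_{i+1}\text{ is existential},\\ p^2s_{i+1}+s_i&\text{if }v_{i+1}\text{ is universal}.\end{cases}
$$

For $i<n$, the gate $y_i$ receives the expectation, over the next pair of coins, of what $y_{i+1}$ passes. All received amounts and all $\theta_i$ lie in $[0,m]$. Hence $y_i$ passes $s_i$ if its pair is $(1,1)$, and it passes $0$ if its pair is $(0,0)$.

We claim that if the first $i$ pairs are valid, then $y_i$ passes $s_i$ times the truth value of the formula under the assignment they encode. For $i=n$ this follows from the choice of $\theta_n$. For $i<n$, let $t,t'\in\{0,1\}$ be the truth values for the two choices of $v_{i+1}$. By induction, $y_i$ receives

$$
p^2s_{i+1}+s_i(t+t').
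$$

It therefore passes $[s_i(t+t')]_{s_i}$ in the existential case and $[s_i(t+t'-1)]_{s_i}$ in the universal case. These are $s_i(t\vee t')$ and $s_i(t\wedge t')$, as claimed.

The values of the two games with $y_0=1$ and $y_0=0$ thus differ by $p^2s_1+p(1-p)s_1(t+t')$, where $t,t'$ now refer to the two choices of $v_1$. This difference determines the truth of the formula. ∎

### 4.2. Extracting two states

We may use constants, even though the template need not define them.

**Lemma 4.2.** Evaluating closed formulae with constants reduces to $\mathrm{Val}(T)$.

*Proof.* Replace each constant $a$ by a free variable $z_a$. This gives a $d$-ary function $V\in\mathcal C$, and we want its value at the assignment $\iota$ with $z_a=a$.

Let $E$ be the set of points at which every $d$-ary member of $\mathcal C$ takes the same value as at $\iota$. For each $z\notin E$, choose $G_z\in\mathcal C$ with $G_z(z)\ne G_z(\iota)$. Then

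$$
\prod_{z\notin E}\frac{G_z-G_z(z)}{G_z(\iota)-G_z(z)}
$$

is the indicator function of $E$. Expanding the product writes it as a rational combination $\sum_kc_kH_k$ with $H_k\in\mathcal C$. This combination depends only on $T$. Since $V$ itself is constant on $E$,

$$
|E|\cdot V(\iota)=\sum_kc_k\sum_zV(z)H_k(z).
$$

Each inner sum is a known multiple of the value of a formula without constants. ∎

The next lemma finds two states between which the player can be made nearly indifferent, while all other states are either copies of them or clearly worse.

**Lemma 4.3.** Suppose $(P,F,U)$ is a reversal. Then there are disjoint sets $A,B\subseteq U$, elements $a\in A$ and $b\in B$, and functions $K,w_+,w_-\in\mathcal C^c$ with the following properties.

1. $K$ is a symmetric positive semidefinite matrix with support $U\times U$, and $K(a,a)K(b,b)>K(a,b)^2$.
2. $w_+$ and $w_-$ are unary with support $U$, and $w_+(a)>w_+(b)$ while $w_-(a)<w_-(b)$.
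3. The rows of $K$ and the values of $w_\pm$ are constant on $A$ and constant on $B$.
4. For both signs and every $c\in U\setminus(A\cup B)$, both $w_\pm(a)$ and $w_\pm(b)$ are strictly better for $P$ than $w_\pm(c)$.

*Proof.* Let $g_1,\ldots,g_q$ be the columns of $F$ with support $U$, and put

$$
K(x,x')=g_1(x)g_1(x')\sum_hF(x,h)F(x',h).
$$

This is a Gram matrix with support $U\times U$. Extend the list of columns to $g_1,\ldots,g_r$ by adding $K(\cdot,y)$ and $K^2(\cdot,y)$ for all $y\in U$. All these functions lie in $\mathcal C^c$ and have support $U$. For $c\in U$, define

$$
p_c=(\ln g_1(c),\ldots,\ln g_r(c))\in\mathbb R^r .
$$

For $t\in\mathbb R^r$, let $M(t)$ be the set of $c\in U$ for which $\langle t,p_c\rangle$ is best for $P$. Note that $M(t')\subseteq M(t)$ for all $t'$ close enough to $t$. Call the hyperplanes $(p_c-p_{c'})^\perp$ with $p_c\ne p_{c'}$ *walls*.

Let $e_j$ be the unit vectors. Choose a small vector $t^0$ with positive entries such that, for $j\le q$,

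- $M(t^0+e_j)\subseteq M(e_j)$,
- the points $t^0+e_j$ lie on no wall, and
- the segments between these points meet no intersection of two distinct walls.

The first condition holds for all small $t^0$, and the other two exclude only a set of measure zero.

The set $M(e_j)$ consists of the best moves of $g_j$, and these sets have no common element. Hence $M(t^0+e_1)\ne M(t^0+e_j)$ for some $j\le q$. On the segment between these two points there must be a point $t^*$ such that $M(t^*)$ contains elements with different vectors $p_c$. Otherwise $M$ would be locally constant along the segment, and hence constant.

The point $t^*$ lies on exactly one wall. All differences $p_c-p_{c'}$ with $c,c'\in M(t^*)$ are orthogonal to $t^*$, so they are parallel. Thus the points $p_c$ with $c\in M(t^*)$ lie on a line. Let $p_a\ne p_b$ be the two extreme ones.

The segment crosses the wall $(p_a-p_b)^\perp$ without lying in it. Therefore $\langle e_j-e_1,p_a-p_b\rangle\ne0$, which means

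$$
g_j(a)/g_j(b)\ne g_1(a)/g_1(b).
$$

So rows $a$ and $b$ of $F$ are linearly independent, and item 1 follows.

We next show that no $p_c$ lies strictly between $p_a$ and $p_b$. Suppose $p_c=\vartheta p_a+(1-\vartheta)p_b$ with $0<\vartheta<1$. The coordinates belonging to $K$ give $K(c,y)=K(a,y)^\vartheta K(b,y)^{1-\vartheta}$ for all $y\in U$. Rows $a$ and $b$ of $K$ are not proportional, so Hölder's inequality is strict:

$$
K^2(c,a)=\sum_{y\in U}K(a,y)^\vartheta K(b,y)^{1-\vartheta}K(y,a)
<K^2(a,a)^\vartheta\,K^2(b,a)^{1-\vartheta}.
$$

The coordinate belonging to $K^2(\cdot,a)$ requires equality here, a contradiction.

Hence $M(t^*)=A\cup B$, where $A=\{c:p_c=p_a\}$ and $B=\{c:p_c=p_b\}$. Choose positive rational points close to $t^*$, one on each side of the wall, and scale them to integer vectors $t^+$ and $t^-$. Let $w_\pm$ be the pointwise products $\prod_ig_i^{\,t_i^\pm}$. With the signs named appropriately, items 2 to 4 hold. ∎

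### 4.3. Simulating attractive games

Fix the objects of Lemma 4.3, and let $\omega$ be the ratio of the largest to the smallest entry of $K$ on $U\times U$. For $x\in\{a,b\}$, write $\bar x=1$ if $x=a$ and $\bar x=0$ if $x=b$. We show that arbitrary fields and couplings can be realized with exponential precision.

**Lemma 4.4.** Let $n$ and $L$ be given in unary. Let fields $\beta_i$, bounded by a constant, and couplings $J_{ij}\in[0,1]$ be given, each computable to any precision in polynomial time. In polynomial time one can construct a formula with constants that defines a function $W$ with support $U^n$, together with a rational $C>0$, such that:

1. For $x\in\{a,b\}^n$,
$$
\Big|\ln\frac{W(x)}C-\sum_i\beta_i\bar x_i-\sum_{i<j}J_{ij}\bar x_i\bar x_j\Big|\le2^{-L}.
$$
2. Replacing an argument in $A$ by $a$, or an argument in $B$ by $b$, leaves $W$ unchanged. On $U^n$, replacing an argument outside $A\cup B$ by $a$ makes $W$ better for $P$ by a factor of at least $\omega$.

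*Proof.* On $\{a,b\}^2$, the function $\ln K^\ell(x,y)$ is an affine function of $\bar x,\bar y$ plus $\gamma_\ell\,\bar x\bar y$, where

$$
\gamma_\ell=\ln\frac{K^\ell(a,a)K^\ell(b,b)}{K^\ell(a,b)^2}.
$$

We first determine the size of $\gamma_\ell$. On $U$, the matrix $K$ is positive and positive semidefinite. It has eigenvalues $\lambda_1>\lambda_2\ge\dots\ge0$ and orthonormal eigenvectors $v_k$, with $v_1$ positive. Put

$$
\psi_\ell(x)=\big((\lambda_k/\lambda_1)^{\ell/2}\,v_k(x)/v_1(x)\big)_{k\ge2}.
$$

Then $K^\ell(x,y)=\lambda_1^\ell v_1(x)v_1(y)\,(1+\langle\psi_\ell(x),\psi_\ell(y)\rangle)$. With $\alpha=\psi_\ell(a)$ and $\alpha'=\psi_\ell(b)$, we get

$$
e^{\gamma_\ell}-1=\frac{|\alpha-\alpha'|^2+|\alpha|^2|\alpha'|^2-\langle\alpha,\alpha'\rangle^2}{(1+\langle\alpha,\alpha'\rangle)^2}.
$$

Both vectors tend to zero, and

$$
0\le|\alpha|^2|\alpha'|^2-\langle\alpha,\alpha'\rangle^2\le|\alpha|^2|\alpha-\alpha'|^2.
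$$

Moreover, $|\alpha-\alpha'|^2$ is a nonnegative combination of the powers $(\lambda_k/\lambda_1)^\ell$. It is nonzero for $\ell=1$ because $\gamma_1>0$. Hence all $\gamma_\ell$ are positive, and $\gamma_\ell\sim c\rho^\ell$ for constants $c>0$ and $0<\rho<1$.

Let $Y\ge1$ be a constant that is at least twice each of the numbers $|\ln(w_\pm(a)/w_\pm(b))|$. Choose an integer $\kappa$ with $Y\le\kappa\gamma_1$ and $2\gamma_\ell\le\kappa\gamma_{\ell+1}$ for all $\ell$. Every number in $[0,Y]$ then has an approximation

$$
\sum_{\ell\le\Lambda}k_\ell\gamma_\ell,\qquad k_\ell\in\{0,\ldots,\kappa\}, \tag{4.1}
$$

with error at most $2\gamma_\Lambda$. To find it, choose the digits in order, keeping the remainder after step $\ell$ in $[0,2\gamma_\ell]$. The slack in this interval allows us to compute with polynomially many bits. We take $\Lambda=O(L+\log n)$ so large that $4n^2\gamma_\Lambda\le2^{-L}$.

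The function $W$ is a product built in four steps.

(i) For each pair $i<j$, expand $J_{ij}$ as in (4.1) and include $k_\ell$ factors $K^\ell(x_i,x_j)$. This sets the couplings, but it also creates unwanted fields.

(ii) For each $i$ and each $\ell\le\Lambda$, include $\kappa$ factors $K^\ell(x_i,b)$. Exchanging one of them for $K^\ell(x_i,a)$ later will raise the field of $x_i$ by exactly $\gamma_\ell$.

(iii) For each $i$, include $N$ factors $w_+(x_i)$ and $N$ factors $w_-(x_i)$, where $N$ is fixed below. Add further factors of one of these two kinds until the field of $x_i$ lies in $[\beta_i-Y,\beta_i]$. Polynomially many suffice.

(iv) Expand the remaining deficit as in (4.1), and make the corresponding exchanges among the factors from step (ii).

With $C=W(b,\ldots,b)$, item 1 holds. The first part of item 2 follows from Lemma 4.3(3).

For the second part, consider the product of all factors that are powers of $K$. Its values at any two points of $U^n$ differ by a factor of at most $2^{\mathrm{poly}(n,L)}$, and this bound does not depend on $N$. When an argument outside $A\cup B$ is replaced by $a$, each of its factors $w_\pm$ improves by a constant factor greater than one, by Lemma 4.3(4). A polynomially large $N$ therefore gives item 2. ∎

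It remains to supply coins. A randomized variable cannot be confined to the two states, so we let the player read it through a strong interaction.

**Proposition 4.5.** If $T$ has a reversal, or $\mathrm{Feas}(T)$ is PSPACE-hard, then $\mathrm{Val}(T)$ is PSPACE-hard.

*Proof.* By Lemma 4.2 we may use constants, which settles the second case. Suppose that there is a reversal.

For $y\in U$, put $\chi(y)=\ln(K(y,a)/K(y,b))$. Lemma 4.3(1) gives $\chi(a)>\chi(b)$. Fix $\tau$ strictly between these two numbers such that $e^\tau$ is rational and

$$
\delta=\min_{y\in U}|\chi(y)-\tau|>0 .
$$

Let $U_1$ be the set of $y\in U$ for which $K(y,a)e^{-\tau}$ is better for $P$ than $K(y,b)$, and let $U_0=U\setminus U_1$. Each of these sets contains one of $a$ and $b$. Define the positive rationals

$$
m_1=\frac1d\sum_{y\in U_1}K(y,a)e^{-\tau},\qquad
m_0=\frac1d\sum_{y\in U_0}K(y,b),\qquad
p=\frac{m_1}{m_0+m_1}.
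$$

We reduce from attractive games for this $P$ and $p$. Let $u$ be the payoff of such a game with $k$ coins. Let $H\ge1$ bound the sum of the absolute values of its coefficients, and let $\Delta$ be an integer of polynomial length such that $\Delta\cdot\mathrm{val}(u)$ is an integer. Choose a rational $\varepsilon>0$ of polynomial length and a polynomially bounded $L$ with

$$
2\varepsilon H<\delta,\qquad \varepsilon H^2\le\frac1{8\Delta},\qquad 2^{-L}\le\frac{\varepsilon}{32\Delta}.
$$

Translate a decision $\xi_i$ into the quantifier $Px_i$. Translate a coin $\xi_i$ into $\mathsf Ry_i\,Px_i$, with the additional constraint $K(y_i,x_i)$. Multiply these constraints by the function $W$ of Lemma 4.4 for the couplings $\varepsilon J_{ij}$ and the fields $\varepsilon\beta_i$, where the field of each coin is lowered by $\tau$.

By Lemma 4.4(2) and the choice of $\omega$, every value of $x_i$ can be replaced by $a$ or $b$ without harming $P$, whatever the other variables are. Values outside $U$ exist only when $P=\exists$, and they have weight zero. Since quantifiers are monotone, we may restrict all $x_i$ to $\{a,b\}$ without changing the value. We then replace $W$ by

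$$
C\exp\Big(\varepsilon u(\bar x)-\tau\sum_{\text{coins }i}\bar x_i\Big),
$$

which changes the value by a factor of at most $\exp(2^{-L})$.

We claim that the resulting value is

$$
C\,(m_0+m_1)^k\,\mathrm{val}(e^{\varepsilon u}),
$$

where $\mathrm{val}(e^{\varepsilon u})$ is the value of the Boolean game with payoff $e^{\varepsilon u}$. We argue by backward induction along the prefix. Decisions correspond directly.

At a coin, let $G_0$ and $G_1$ be the two continuation values of the Boolean game. Both lie in $[e^{-\varepsilon H},e^{\varepsilon H}]$. Up to a common factor, the player compares $K(y_i,a)e^{-\tau}G_1$ with $K(y_i,b)G_0$. Since $2\varepsilon H<\delta$, the player chooses $a$ for $y_i\in U_1$ and $b$ for $y_i\in U_0$. Outcomes $y_i\notin U$ contribute nothing. Averaging over $y_i$ gives

$$
m_1G_1+m_0G_0=(m_0+m_1)\big(pG_1+(1-p)G_0\big),
$$

which proves the claim.

Dividing the value of the constructed formula by $C(m_0+m_1)^k$ thus yields a number $Z$ with

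$$
|Z-\mathrm{val}(e^{\varepsilon u})|\le6\cdot2^{-L}.
$$

Pointwise, $|e^{\varepsilon u}-1-\varepsilon u|\le\varepsilon^2H^2$. Quantifiers are monotone and commute with increasing affine maps, so

$$
|\mathrm{val}(e^{\varepsilon u})-1-\varepsilon\,\mathrm{val}(u)|\le\varepsilon^2H^2 .
$$

Hence $(Z-1)/\varepsilon$ differs from $\mathrm{val}(u)$ by less than $1/(2\Delta)$ and determines it. Lemma 4.1 completes the proof. ∎

This also completes the proof of Theorem 2.2.

## 5. Applications of the trichotomy

We now make the classification explicit in two standard settings and draw a consequence for stochastic programming.

### 5.1. Stochastic Boolean satisfiability

Call a Boolean relation *simple* if it is a conjunction of unit clauses and constraints $x=y$ and $x\ne y$. Call it *decreasing* if, after deleting the coordinates on which it is constant, it is closed under changing a $1$ to a $0$. Define *increasing* dually.

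**Corollary 5.1.** Consider SSAT with arbitrary rational probabilities $0<p<1$ over a finite set $\Gamma$ of Boolean relations.

1. If all relations in $\Gamma$ are simple, the problem is in FP.
2. Otherwise, if all are decreasing or all are increasing, it is equivalent to #P.
3. In every other case, it is equivalent to PSPACE.

*Proof.* We first show that the template is balanced exactly when all relations are simple.

If they are simple, a formula factors over the connected components of its equalities and disequalities. If the component of a free variable $x$ contains another free variable, every column has at most one nonzero entry. Otherwise all columns are proportional. So the template is balanced.

Conversely, suppose the template is balanced, and let $R\in\Gamma$ be nonempty. Choose a maximal set $I$ of nonconstant coordinates, no two of which are always equal or always opposite. It suffices to show that the projection of $R$ onto $I$ is full. If it is not, take a minimal $I'\subseteq I$ whose projection $R'$ is not full. Then $R'\in\mathcal C$ and $|I'|\ge2$.

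For each coordinate, all columns of $R'$ are nonzero by minimality, and not all of them are $(1,1)$. By balance, none is $(1,1)$. So flipping any coordinate changes membership in $R'$, which means that $R'$ is a parity relation. The choice of $I$ excludes $|I'|=2$. Averaging all but two coordinates with probability $1/3$ now gives a positive nonsingular $2\times2$ matrix, contradicting balance.

Next suppose all relations are decreasing. A variable that occurs at a constant coordinate has at most one feasible value. For any other variable, $0$ is best in every column. So there is no reversal. The increasing case is dual.

In the remaining case, some relation has a nonconstant coordinate at which changing a $1$ to a $0$ takes some tuple out of the relation. Average the other coordinates with probabilities concentrated near that tuple. This gives a unary $f\in\mathcal C$ with $f(1)>f(0)>0$. Dually, we obtain $f'\in\mathcal C$ with $f'(0)>f'(1)>0$.

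The matrix $K$ of Lemma 3.4 is positive, and its two columns have different ratios. A high pointwise power of $K$ moves the logarithms of these ratios arbitrarily far apart. Multiplying by copies of $f$ or $f'$ then places zero strictly between them. This is a reversal. ∎

**Example.** SSAT is PSPACE-hard when all constraints are implications $x\to y$, and also when all are equations $x\oplus y\oplus z=0$. For implications, fair coins suffice by the example in Section 2. For equations, biased coins are essential. With fair coins, every player-free definable function is constant on an affine support and hence balanced, so the problem is in FP by Theorem 3.3 and Proposition 3.2.

### 5.2. Languages with equality

Under a mild assumption, the intermediate case disappears on every domain.

**Corollary 5.2.** Suppose $\exists\in\mathcal P$, equality belongs to $\mathcal F$, and $\mathcal M$ contains all rational distributions with full support. Then $\mathrm{Val}(T)$ is in FP if $T$ is balanced and equivalent to PSPACE otherwise.

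*Proof.* Since $\mathsf R^\mu y:(x=y)$ equals $\mu(x)$, every positive rational unary function lies in $\mathcal C$.

Suppose $T$ is not balanced, and take $K,a,b$ from Lemma 3.4. Let $U$ be the connected component of $a$ in $K$. As $K$ is positive semidefinite, its diagonal is positive on $U$. So the columns of $K^d$ at $a$ and at $b$ both have support $U$. The matrices $K$ and $K^d$ have the same kernel, so the minor of $K^d$ at $\{a,b\}$ is positive.

We can therefore choose a positive weight $w$, very small outside $\{a,b\}$, such that $w(x)K^d(x,a)$ is maximal only at $a$ and $w(x)K^d(x,b)$ is maximal only at $b$. This is a reversal. ∎

### 5.3. Multistage stochastic linear programming

In a multistage stochastic linear program, real decisions may depend on the random data revealed so far. The linear constraints must hold almost surely, and the expectation of a linear objective is maximized. Dyer and Stougie [DS06] proved PSPACE-hardness for a variant in which the distributions depend on earlier decisions, leaving open the standard model in which they do not.

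**Corollary 5.3.** Computing the optimal value of a multistage stochastic linear program is PSPACE-hard, even when only right-hand sides are random and these are independent fair coins.

*Proof.* Take an attractive game with $P=\exists$ and $p=1/2$. Use one stage for each variable, with a real decision $x_i\in[0,1]$. If $\xi_i$ is a coin, add the constraint $x_i=\xi_i$. In the last stage, replace each product $\xi_i\xi_j$ by a variable $t_{ij}\ge0$ with $t_{ij}\le x_i$ and $t_{ij}\le x_j$.

Written out over the scenario tree, this program has integral right-hand sides. Each row has at most two nonzero entries, at most one being $+1$ and at most one being $-1$. The matrix is thus totally unimodular, and there is an integral optimum. Since $J_{ij}\ge0$, the optimal value equals the value of the game, and Lemma 4.1 applies. ∎

## 6. Conclusion and future work

We have classified stochastic constraint satisfaction over all finite constraint languages into three degrees: FP, #P and PSPACE. The efficiently solvable languages are inherited from counting. Among the others, the deciding question is whether the set of feasible moves determines an optimal move. If it does, and feasibility is not itself PSPACE-hard, then Boolean reasoning and counting suffice. If it does not, a single reversal makes the problem as hard as general SSAT. In particular, no language gives an intermediate level of the counting hierarchy unless that level collapses to one of the three degrees.

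Three questions remain open. First, the existence of a reversal is semi-decidable for finite $\mathcal M$, and Section 5 makes it explicit in important cases, but we do not know whether it is decidable in general. Second, our reductions are Turing reductions, and it would be desirable to have many-one reductions for the threshold problem. Third, the hardness proof uses exponentially precise values. A corresponding classification of approximation would be of direct interest for the verification of probabilistic systems.
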